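# Convergence of Discrete Energies on Subdivisions of the Sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** *I consider the iterated preimages of a graph under a postcritically finite rational map without periodic critical points. I prove that all local energies on these graphs converge to multiples of the Dirichlet integral if and only if the map is not a Lattès map. For such maps it follows that Cannon's combinatorial modulus converges to a constant multiple of the conformal modulus, and that the random walk converges to Brownian motion run with the measure of maximal entropy. Earlier results gave estimates up to bounded factors.*

MSC: 31C25, 37F10, 60F17. Key Words: Dirichlet Forms, Subdivision Rules, Rational Maps, Combinatorial Modulus, Random Walks

## 1. Introduction

This paper is about the graphs obtained by repeatedly subdividing a tiling of the sphere according to a fixed rule. Two well-known examples are the pentagonal rule of Bowers and Stephenson [3], which cuts every pentagon into six, and the snowsphere of Meyer [17], where every square is replaced by thirteen. Up to a finite branched covering, the $n$-th graph in these examples is

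$$G_n=f^{-n}(G_0),$$

where $f$ is a rational map whose critical points are all strictly preperiodic [5], [17]. I will consider all graphs of this form. They have bounded valence, but are usually far from being lattices. For the snowsphere, $G_n$ has about $13^n$ vertices and diameter about $3^n$. The exceptions come from the Lattès maps, for which $G_n$ is a quotient of a periodic graph.

The graphs are combinatorial objects, while the sphere on which $f$ acts has a conformal structure. A natural problem is whether the graphs recover this structure in the limit. It has two classical forms. The first asks whether the combinatorial modulus of a ring converges, and whether its limit is proportional to the conformal modulus. The second asks for the scaling limit of the random walk on $G_n$.

What is known holds up to bounded factors. Cannon's combinatorial Riemann mapping theorem [4] compares the two moduli within a multiplicative constant, and bounds of this kind hold for the rules considered here (see [2], [14]). For lattices the factor cannot in general be removed [6], [25]. Murugan [20] proved sub-Gaussian heat kernel bounds for the walk on the snowsphere graphs and on related graphs. Such bounds give limits along subsequences, but do not identify them. To my knowledge, neither problem has been solved for the non-Lattès rules, even in the two examples above.

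Exact limits are known in other settings. Gwynne, Miller and Sheffield [13] treat walks in ergodic scale-free random environments, and [21] treats critical FK–Ising maps. Kenyon and Stephenson [15] prove convergence of shapes in conformal tilings built from Euclidean substitution tilings. On Sierpinski carpets there are the uniqueness theorem of [1] and the convergence theorems of [7], [8].

In this paper I solve both problems for every map in the above class which is not a Lattès map. I consider a family of convex energies on $G_n$, not necessarily quadratic. All of them converge to multiples of the Dirichlet integral if and only if $f$ is not a Lattès map (Theorem 5.3). The convergence of the moduli (Theorem 6.1) and the invariance principle (Theorem 6.5) follow. The limits are along the full sequence, and no symmetry is required of the graph or of the conductances.

The method comes from Peirone's paper [22] on the uniqueness of eigenforms on finitely ramified fractals. There, as in [24], two energies are compared through the functions on which their ratio is extremal. These functions form sets invariant under restriction to cells. By iterating the restriction at a fixed vertex, one finds Perron–Frobenius eigenvectors in these sets. Uniqueness fails exactly when the eigenvectors contain two disjoint *stable* subsets.

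Here I compare the discrete energies with the Dirichlet integral in the same way. The fixed vertex is replaced by a periodic point of $f$, and the finitely many eigenvectors by a circle of linear functions in the Koenigs coordinate. Two disjoint stable subsets of this circle exist only for Lattès maps.

Some other ideas are borrowed too. Dense rotations were used to obtain isotropy by Radin and Sadun [23]. The use of the linearizing map in Lemma 4.1 is in the spirit of [10]. The minimum problems of Section 3 are those of Dal Maso and Modica [9], and Lemma 5.2 uses the blow-up method of Fonseca and Müller [12].

## 2. Notation and Preliminary Results

Throughout, $f$ is a rational map of degree $d\ge2$. I assume that its postcritical set $P$ is finite and that no critical point is periodic. Distances, discs, gradients and the area $|X|=\int_X dA$ are spherical. I put

$$\mathcal D(u,X)=\int_X|\nabla u|^2\,dA,$$

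and omit $X$ when it is the whole sphere. This quantity is conformally invariant. A *branch* of $f^{-k}$ is a holomorphic map $g$ on a connected open set with $f^k\circ g=\mathrm{id}$. The letters $C,c$ denote positive constants independent of $n$.

I recall three standard facts (see [2], [18]).

(F1) The Julia set is the whole sphere. Thus backward orbits and repelling periodic points are dense, and every nonempty open set is mapped onto the sphere by all large iterates.

(F2) The local degrees of the iterates of $f$ are bounded by a constant $\kappa$.

(F3) There is $\vartheta<1$ such that, if $B$ is a small enough disc, every component of $f^{-n}(B)$ lies in a hemisphere and has diameter at most $C\vartheta^n$.

The map $f$ is a *Lattès map* if a nonconstant holomorphic map from a torus to the sphere semiconjugates an affine map to $f$. This holds for $f$ if it holds for an iterate. In that case $f\circ\Theta=\Theta\circ A$, where $A$ is affine and $\Theta:\mathbb C\to\mathbb C/\Gamma$ is the quotient map of a cocompact discrete group of Euclidean motions, branched exactly over $P$ [19].

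Let $G_0$ be a finite connected graph embedded in the sphere, with at least one edge. I assume that every point of $P$ is a vertex or lies in a face, and that no face contains two points of $P$. Put $G_n=f^{-n}(G_0)$ and $V_n=f^{-n}(V_0)$, where $V_0$ is the set of vertices of $G_0$. The faces of $G_n$ are topological discs, so $G_n$ is connected. By (F2), its vertices and faces have bounded degrees.

An *$n$-tile* $t$ is the closure of a face $t^\circ$ of $G_n$. For $u:V_n\to\mathbb R$, I denote by $\operatorname{osc}_tu$ the oscillation of $u$ on the vertices of $t$.

A *local energy* assigns to every tile $t$, of every level, a function $e_t$ of the values at the vertices of $t$. I put $E_n(u)=\sum_te_t(u)$, the sum being over the $n$-tiles, and require the following.

(E1) $e_t^{1/2}$ is a seminorm, and $e_t(u)\le C(\operatorname{osc}_tu)^2$.

(E2) $\sum_t(\operatorname{osc}_tu)^2\le CE_n(u)$.

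(E3) $e_{g(t)}(u)=e_t(u\circ g)$ whenever $g$ is a branch of some $f^{-k}$ defined near $t$.

For example, give positive conductances $c(e)$ to the edges of $G_0$ and lift them to $G_n$. Sharing every edge between its two sides, we get the local energy

$$E_n(u)=\sum_{e=xy}c(e)\big(u(x)-u(y)\big)^2.\tag{2.1}$$

I also fix a triangulation $\mathcal R_0$ which contains $G_0$ in its 1-skeleton and $P\cup V_0$ among its vertices. Its preimage $\mathcal R_n$ consists of triangles mapped homeomorphically by $f^n$ onto those of $\mathcal R_0$. Every $n$-tile is a union of a bounded number of them.

**Lemma 2.1.** *i) Every $n$-tile $t$ satisfies $\operatorname{diam}t\le C\vartheta^n$ and $(\operatorname{diam}t)^2\le C|t^\circ|$.*

*ii) For every $\varepsilon>0$ there is $\eta>0$ such that $|X|<\eta$ implies $|f^{-k}X|<\varepsilon$ for all $k$.*

*iii) For every nonempty open set $X$ there is $c(X)>0$ such that, for all continuous $w\ge0$,*

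$$\liminf_{k\to\infty}\int_{f^{-k}X}w\,dA\ \ge\ c(X)\int w\,dA .$$

Proof. Cover the sphere by finitely many discs $B$, which I call *good*, such that (F3) applies to $2B$ and $2B$ contains no point of $P$ except possibly its centre. Identify $2B$ with the unit disc $\mathbb D$ by a Möbius map sending the centre to $0$.

For a component $W$ of $f^{-n}(2B)$ there is a conformal map $\phi:\mathbb D\to W$ with $f^n(\phi(w))=w^j$, where $j\le\kappa$. By Koebe's distortion theorem, $|\phi'(w)|$ is comparable to $|\phi'(0)|$ when $w^j\in B$. Hence, if $Y\subset B$ and $Y'\subset W$ is mapped by $f^n$ onto $Y$, then

$$\operatorname{diam}Y'\le C|\phi'(0)|,\qquad c|Y|\le|\phi'(0)|^{-2}|Y'|\le C|Y|^{1/\kappa}.\tag{2.2}$$

i) Write every triangle of $\mathcal R_0$ as a finite union of connected sets with nonempty interior, each contained in a good disc. This divides every $n$-tile $t$ into a bounded number of connected pieces. By (F3) and (2.2), each piece has diameter at most $C\vartheta^n$, and at most $C|t^\circ|^{1/2}$.

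ii) By (2.2), the sum of $|\phi'(0)|^2$ over the components $W$ is bounded. Now sum the upper bound in (2.2).

iii) Choose $k_1$ such that $Y=B\cap f^{-k_1}X$ is nonempty for every good $B$. By (2.2), $f^{-n}Y$ occupies a fixed proportion of every set $W\cap f^{-n}B$. These sets have diameters tending to zero and cover the sphere with bounded overlap. The claim follows from the uniform continuity of $w$. ∎

By (E1) and Lemma 2.1 i), every Lipschitz function $h$ satisfies

$$e_t(h)\le C(\operatorname{osc}_th)^2\le C\operatorname{Lip}(h|_t)^2\,|t^\circ|.\tag{2.3}$$

**Lemma 2.2.** *There is a linear map which extends every $u:V_n\to\mathbb R$ to a smooth function $\tilde u$ with $\mathcal D(\tilde u)\le CE_n(u)$. On every tile, and on every edge, $\tilde u$ lies between the minimum and the maximum of $u$ on the vertices of that tile or edge.*

Proof. Take a smooth partition of unity subordinate to the open stars of the vertices of $\mathcal R_0$. Lift it by $f^n$ to a partition $(\chi_v)$ subordinate to the open stars of $\mathcal R_n$.

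At a vertex of $\mathcal R_n$ lying inside an edge or a face of $G_n$, define $u$ as its mean over the vertices of that edge or face. Put $\tilde u=\sum_vu(v)\chi_v$. On a triangle contained in the tile $t$ we have $|\nabla\tilde u|\le C\operatorname{osc}_tu\,|(f^n)'|$, and $f^n$ is injective there. So $\mathcal D(\tilde u,t)\le C(\operatorname{osc}_tu)^2$, and (E2) concludes the proof. ∎

I say that *$E_n$ converges to $\sigma\mathcal D$* if the two conditions below hold. This is Γ-convergence in $L^2$, with $\mathcal D=+\infty$ outside $W^{1,2}$.

(a) If $\tilde u_n\to u$ in $L^2$, then $\liminf E_n(u_n)\ge\sigma\mathcal D(u)$.

(b) For every smooth $u$ there are $u_n$ with $\tilde u_n\to u$ in $L^2$ and $\limsup E_n(u_n)\le\sigma\mathcal D(u)$.

## 3. Extremal Functions

Fix a local energy. In this section $U$ is open and $h$ is of class $C^1$ near $\overline U$. A vertex of $G_n$ is *inner* for $U$ if all the $n$-tiles containing it lie in $U$. Put

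$$m_n(h,U)=\min\Big\{\sum_{t\subset U}e_t(u):\ u=h\text{ at the vertices in }U\text{ which are not inner}\Big\}.$$

Then $m_n(\cdot,U)^{1/2}$ is a seminorm vanishing on the constants, and by (2.3)

$$m_n(h,U)\le C\operatorname{Lip}(h|_U)^2|U|.\tag{3.1}$$

Let $U_1,\dots,U_q$ be disjoint open subsets of $U$. Use a minimizer in every $U_i$, and $h$ elsewhere. This gives

$$m_n(h,U)\le\sum_im_n(h,U_i)+C\operatorname{Lip}(h|_U)^2|R_n|,\tag{3.2}$$

where $R_n$ is the union of the $n$-tiles contained in $U$ but in no $U_i$. For fixed sets $U_i$ we have $\limsup|R_n|\le|U\setminus\bigcup U_i|$.

A branch $g$ of $f^{-k}$ defined near $\overline U$ matches the $n$-tiles and the inner vertices of $U$ with the $(n+k)$-tiles and the inner vertices of $g(U)$. So, by (E3),

$$m_{n+k}\big(h,g(U)\big)=m_n(h\circ g,U).\tag{3.3}$$

I call $h$ a *coordinate function* on $U$ if $h=\operatorname{Re}\psi$, with $\psi$ univalent near $\overline U$. The extremal ratio is

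$$\sigma=\sup\ \limsup_{n\to\infty}\frac{m_n(h,D)}{\mathcal D(h,D)},\tag{3.4}$$

where the supremum is over all discs $D$ and all coordinate functions $h$ on $D$. Summing (2.3) over the tiles in $D$ shows that $\sigma<\infty$.

**Lemma 3.1.** *For all $U$ and $h$ we have $\limsup_nm_n(h,U)\le\sigma\mathcal D(h,U)$.*

Proof. Let $\varepsilon>0$. On every small enough disc $D\subset U$ there is a coordinate function, or a constant, $\ell$ with $\operatorname{Lip}((h-\ell)|_D)\le\varepsilon$. By (3.1) and (3.4),

$$\limsup_n m_n(h,D)^{1/2}\le\big(\sigma\mathcal D(h,D)\big)^{1/2}+C\varepsilon|D|^{1/2}.$$

Fill $U$, up to area $\varepsilon$, with finitely many disjoint discs of this kind. Apply (3.2) and let $\varepsilon\to0$. ∎

To avoid repeated extractions of subsequences, let $\omega$ be a nonprincipal ultrafilter on $\mathbb N$. Put $m_\omega=\lim_\omega m_n$ and $m_{\omega+k}=\lim_\omega m_{n+k}$. The *extremal functions* are the elements of

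$$A_\omega(U)=\big\{h:\ m_\omega(h,U)=\sigma\mathcal D(h,U)\big\}.$$

These sets play the role of the spaces $A^+$ in [22].

**Proposition 3.2.** *i) $A_\omega(U)$ is closed under multiplication by real numbers, addition of constants, and $C^1$ convergence near $\overline U$.*

*ii) If $U'\subset U$ and $|\partial U'|=0$, then $A_\omega(U)\subset A_\omega(U')$.*

*iii) If $g$ is a branch of $f^{-k}$ defined near $\overline U$ and $h\in A_{\omega+k}(g(U))$, then $h\circ g\in A_\omega(U)$.*

Proof. i) follows from (3.1), and iii) from (3.3). For ii), let $h\in A_\omega(U)$. By (3.2) and Lemma 3.1,

$$\sigma\mathcal D(h,U)=m_\omega(h,U)\le m_\omega(h,U')+\sigma\mathcal D(h,U\setminus\overline{U'}).$$

Thus $m_\omega(h,U')\ge\sigma\mathcal D(h,U')$. Lemma 3.1 gives the opposite inequality. ∎

## 4. Stable Sets of Directions

Fix a repelling periodic point $p\notin P$, with period $s$ and multiplier $\lambda$. Let $L$ be its linearizing map. This is a meromorphic function on $\mathbb C$ such that

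$$L(0)=p,\qquad L'(0)\ne0,\qquad f^s(L(\zeta))=L(\lambda\zeta).$$

Its critical values lie in $P$. After a rescaling, $L$ is univalent on $\{|\zeta|<2\}$ and omits $P$ there. Put $B_0=L(\{|\zeta|<1\})$, and use $\zeta$ as a coordinate near $\overline{B_0}$.

The map $g_0:\zeta\mapsto\zeta/\lambda$ is a branch of $f^{-s}$. I put $Th=h\circ g_0$ and

$$\bar u_\theta=\operatorname{Re}(\theta\zeta),\qquad\theta\in S^1=\{|\theta|=1\}.$$

These functions replace the Perron–Frobenius eigenvectors of [22]. Indeed, if $\psi$ is univalent on $B_0$, Koebe's theorem gives

$$\psi(\lambda^{-j}\zeta)=\psi(0)+\psi'(0)\lambda^{-j}\big(\zeta+O(|\lambda|^{-j})\big)\qquad(|\zeta|<2),\tag{4.1}$$

uniformly in $\psi$. So, up to a constant and a factor, $T^j\operatorname{Re}\psi$ is close to some $\bar u_\theta$ when $j$ is large.

For $a\in L^{-1}(p)$, let $\gamma_a$ be the conformal germ such that $\gamma_a(0)=a$ and $L\circ\gamma_a=L$. Put $\theta_a=\gamma_a'(0)/|\gamma_a'(0)|$. I say that a closed set $\Sigma\subset S^1$ is *stable* if $\theta_a\Sigma\subset\Sigma$ for every $a\in L^{-1}(p)$.

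**Lemma 4.1.** *The closure $H$ of the set of the $\theta_a$ is a subgroup of $S^1$. Any two nonempty stable sets meet if and only if $H=S^1$. If $H\ne S^1$, then $f$ is a Lattès map.*

Proof. Let $a,b\in L^{-1}(p)$, and suppose that $\lambda^{-j}b$ lies in a fixed small disc about $0$ on which $\gamma_a$ is defined. The germ

$$\gamma(\zeta)=\lambda^j\gamma_a\big(\lambda^{-j}\gamma_b(\zeta)\big)$$

satisfies $L\circ\gamma=L$, by the functional equation. Hence it is one of the germs $\gamma_c$, and

$$\gamma_c'(0)=\gamma_a'(\lambda^{-j}b)\,\gamma_b'(0).\tag{4.2}$$

Letting $j\to\infty$ gives $\theta_a\theta_b\in H$. A closed subsemigroup of $S^1$ is a subgroup. The stable sets are then the closed unions of cosets of $H$, and the second assertion follows.

Suppose $H\ne S^1$, so that $H$ is finite. By (F1), the set

$$Q=\bigcup_{j\ge0}\lambda^{-j}L^{-1}(p)=L^{-1}\Big(\bigcup_{j\ge0}f^{-sj}(p)\Big)$$

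is dense in $\mathbb C$. By (4.2), $\gamma_a'/|\gamma_a'|$ takes values in $H$ on $Q$ near $0$. The open mapping theorem shows that $\gamma_a'$ is constant.

Therefore the group $\Gamma$ of affine maps $\gamma$ with $L\circ\gamma=L$ acts transitively on $L^{-1}(p)$. The orbit $\Gamma0=L^{-1}(p)$ is discrete and the stabilizer of $0$ is trivial. Thus $\Gamma$ is a discrete group of Euclidean motions. Its translation lattice $\Lambda$ satisfies $\lambda\Lambda\subset\Lambda$, again by the functional equation.

If $\Lambda$ has rank $0$, then $\Gamma0$ is finite. If it has rank $1$, then $\lambda$ is real and $\Gamma0$ lies in two parallel lines. In both cases $Q$ is not dense. So $\Lambda$ has rank $2$, and $L$ descends to the torus $\mathbb C/\Lambda$. Hence $f^s$, and therefore $f$, is a Lattès map. ∎

Now put

$$\Sigma_\omega=\{\theta\in S^1:\ \bar u_\theta\in A_\omega(B_0)\}.$$

This set is closed by Proposition 3.2 i). The next lemma says that the extremal ratio is attained along *every* $\omega$. The reason is that a loss at one level would persist at all later levels.

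**Lemma 4.2.** *For every $\omega$, the set $\Sigma_\omega$ is nonempty.*

Proof. Suppose it is empty. By Lemma 3.1, (3.1) and the compactness of $S^1$, there is $\delta>0$ such that

$$m_\omega(\bar u_\theta,B_0)\le(\sigma-3\delta)\mathcal D(\bar u_\theta,B_0)\qquad\forall\,\theta\in S^1.$$

By (4.1) we can fix $j\ge1$ such that the same inequality, with $2\delta$ in place of $3\delta$, holds for $T^j\operatorname{Re}\psi$ whenever $\psi$ is univalent on $B_0$. Put $D_0=g_0^j(B_0)$ and $D_0^*=B_0$. By (3.3),

$$m_{\omega+sj}(\operatorname{Re}\psi,D_0)\le(\sigma-2\delta)\mathcal D(\operatorname{Re}\psi,D_0)\tag{4.3}$$

for all such $\psi$. The number $\delta$ and the set $D_0$ are now fixed.

Let $U$ be a disc, $h$ a coordinate function on $U$, and $\varepsilon>0$. Take $\eta$ as in Lemma 2.1 ii). Choose discs $D_1,\dots,D_q$, with closures missing $P$, such that $D_0,\dots,D_q$ are disjoint and cover the sphere up to an area less than $\eta$. For $i\ge1$ let $D_i^*$ be a slightly larger concentric disc, whose closure still misses $P$.

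The normalized univalent functions on $D_i^*$ form a compact family in $C^1(\overline{D_i})$, and the seminorms $m_n^{1/2}$ are equicontinuous by (3.1). So (3.4) and (4.3) provide one level $n$ such that, for all $\psi$ univalent on the corresponding $D_i^*$,

$$\begin{aligned}m_n(\operatorname{Re}\psi,D_0)&\le(\sigma-\delta)\,\mathcal D(\operatorname{Re}\psi,D_0),\\ m_n(\operatorname{Re}\psi,D_i)&\le(\sigma+\varepsilon)\,\mathcal D(\operatorname{Re}\psi,D_i)\qquad(i\ge1).\end{aligned}\tag{4.4}$$

Taking $n$ large, we may also assume that the union $R$ of the $n$-tiles contained in no $D_i$ has area less than $\eta$.

Keep $n$ fixed and let $k\to\infty$. Consider the sets $g(D_i)$ contained in $U$, where $g$ is a branch of $f^{-k}$ on $D_i^*$. They are disjoint, and the diameters of the sets $g(D_i^*)$ tend to zero by (F3). Hence, for large $k$, (4.4) applies to $h\circ g$.

An $(n+k)$-tile in $U$ which lies in none of these sets is contained in $f^{-k}R$, or is at distance $o(1)$ from $\partial U$. Such tiles have total area at most $\varepsilon+o(1)$. By (3.2), (3.3) and (4.4),

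$$m_{n+k}(h,U)\le(\sigma+\varepsilon)\mathcal D(h,U)-\delta\,\mathcal D\big(h,U\cap f^{-k}D_0\big)+C\operatorname{Lip}(h|_U)^2\varepsilon+o(1).$$

Apply Lemma 2.1 iii), with $w$ increasing to $1_U|\nabla h|^2$, and then let $\varepsilon\to0$. We obtain

$$\limsup_{N\to\infty}m_N(h,U)\le\big(\sigma-\delta\,c(D_0)\big)\mathcal D(h,U).$$

As $\delta\,c(D_0)>0$ does not depend on $h$ or $U$, this contradicts (3.4). ∎

**Lemma 4.3.** *For every $\omega$, the set $\Sigma_\omega$ contains a coset of $H$.*

Proof. For every $N$, Lemma 4.2 provides $\theta_N\in\Sigma_{\omega+2sN}$. Along a subsequence, $\theta_N(|\lambda|/\lambda)^{2N}$ tends to some $\theta\in S^1$.

Fix $a\in L^{-1}(p)$. For large $N$, the map

$$g_N(\zeta)=\lambda^{-N}\gamma_a(\lambda^{-N}\zeta)$$

sends $\{|\zeta|<2\}$ into $\{|\zeta|<1\}$. It represents a branch of $f^{-2sN}$, because

$$f^{2sN}L\big(g_N(\zeta)\big)=f^{sN}L\big(\gamma_a(\lambda^{-N}\zeta)\big)=f^{sN}L(\lambda^{-N}\zeta)=L(\zeta).$$

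By Proposition 3.2 ii) and iii), $\bar u_{\theta_N}\circ g_N\in A_\omega(B_0)$. Subtract its value at $0$ and multiply by $|\lambda|^{2N}$. Along our subsequence, the resulting functions converge to $\operatorname{Re}(\theta\gamma_a'(0)\zeta)$. By Proposition 3.2 i), $\theta\theta_a\in\Sigma_\omega$. Since $\theta$ does not depend on $a$, we get $\theta H\subset\Sigma_\omega$. ∎

**Corollary 4.4.** *Suppose $H=S^1$, and let $x\notin P$. There is a conformal coordinate $\psi$ near $x$ such that*

$$\lim_{n\to\infty}m_n\big(\operatorname{Re}(b\psi),D\big)=\sigma\mathcal D\big(\operatorname{Re}(b\psi),D\big)$$

*for every $b\in\mathbb C$ and every small disc $D$ centred at $x$.*

Proof. By (F1), some branch $g$ of some $f^{-k}$ maps a neighbourhood of $x$ into $B_0$. Put $\psi=\zeta\circ g$. By Lemma 4.3, $\Sigma_{\omega+k}=S^1$ for every $\omega$. By Proposition 3.2, $\operatorname{Re}(b\psi)\in A_\omega(D)$ for every $\omega$. A bounded sequence with the same limit along all nonprincipal ultrafilters converges. ∎

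## 5. Convergence of the Energies

**Lemma 5.1.** *Condition* (b) *holds with the constant $\sigma$ of* (3.4)*, and $\sigma>0$. We can require $u_n=u$ at the vertices where $\nabla u=0$. For the energies* (2.1) *we can also require $\tilde u_n\to u$ uniformly.*

Proof. Let $u$ be smooth and $\varepsilon>0$. Choose finitely many disjoint discs $D_i\subset\{\nabla u\ne0\}$, of radii less than $\varepsilon$, which cover this set up to area $\varepsilon$. Let $u_n$ be a minimizer for $m_n(u,D_i)$ in every $D_i$, and let $u_n=u$ elsewhere. By (2.3) and Lemma 3.1,

$$\limsup_nE_n(u_n)\le\sigma\mathcal D(u)+C\operatorname{Lip}(u)^2\varepsilon.$$

The extension of $u_n-u|_{V_n}$ vanishes outside the discs and has bounded Dirichlet integral. By Friedrichs' inequality on every $D_i$, its $L^2$ norm is $O(\varepsilon)$. A diagonal argument gives (b).

For (2.1), truncation does not increase the energy. So the values of $u_n$ in $D_i$ can be taken between $\inf_{D_i}u$ and $\sup_{D_i}u$, and the convergence is then uniform.

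Finally, (b), Lemma 2.2 and the lower semicontinuity of $\mathcal D$ give $\mathcal D(u)\le C\sigma\mathcal D(u)$. Thus $\sigma>0$. ∎

**Lemma 5.2.** *If $H=S^1$, then condition* (a) *holds with the same $\sigma$.*

Proof. Passing to a subsequence, we may assume that $E_n(u_n)$ has a finite limit. Then $u\in W^{1,2}$, by Lemma 2.2. Choose a point $x_t$ in every tile. By (E2), we may also assume that the measures

$$\sum_te_t(u_n)\,\delta_{x_t},\qquad\sum_t(\operatorname{osc}_tu_n)^2\,\delta_{x_t}$$

converge weakly to finite measures $\nu$ and $\nu'$.

At almost every point $x\notin P$, both measures have finite densities with respect to area, and $u$ is differentiable in the $L^2$ sense. Fix such a point and write $B_r$ for the disc of centre $x$ and radius $r$. With $\psi$ as in Corollary 4.4, choose $h=\operatorname{Re}(b\psi)+\text{const}$ with the same value and differential as $u$ at $x$. Then

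$$\int_{B_r}|u-h|^2\,dA=o(r^4).$$

Let $0<\varepsilon<1/4$. Take a cutoff $0\le\varphi\le1$ equal to $1$ on $B_{(1-2\varepsilon)r}$ and to $0$ outside $B_{(1-\varepsilon)r}$, with Lipschitz constant $(\varepsilon r)^{-1}$. For large $n$, the function $w_n=h+\varphi(u_n-h)$ is admissible for $m_n(h,B_r)$. It coincides with $u_n$ on the tiles contained in $B_{(1-2\varepsilon)r}$.

On any other tile $t\subset B_r$, and for every $y\in t$, we have

$$\operatorname{osc}_tw_n\le\operatorname{osc}_tu_n+2\operatorname{osc}_th+\frac{\operatorname{diam}t}{\varepsilon r}\Big(|\tilde u_n(y)-h(y)|+\operatorname{osc}_tu_n+\operatorname{Lip}(h)\operatorname{diam}t\Big).$$

Square this and average over $y\in t^\circ$. Using Lemma 2.1 i), we get for large $n$

$$e_t(w_n)\le C(\operatorname{osc}_tu_n)^2+C\operatorname{Lip}(h)^2|t^\circ|+\frac C{(\varepsilon r)^2}\int_{t^\circ}|\tilde u_n-h|^2\,dA.$$

Sum over the tiles and let $n\to\infty$. By Corollary 4.4,

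$$\sigma\mathcal D(h,B_r)\le\nu(\overline{B_r})+C\nu'\big(\overline{B_r}\setminus B_{(1-3\varepsilon)r}\big)+C\operatorname{Lip}(h)^2\varepsilon r^2+\frac C{(\varepsilon r)^2}\int_{B_r}|u-h|^2\,dA.$$

Divide by $|B_r|$, let $r\to0$, and then let $\varepsilon\to0$. The last three terms disappear, so the density of $\nu$ at $x$ is at least $\sigma|\nabla u(x)|^2$. The total mass of $\nu$ is $\lim E_n(u_n)$, and (a) follows. ∎

**Theorem 5.3.** *Let $f$ be a postcritically finite rational map without periodic critical points. The following are equivalent.*

*i) $f$ is not a Lattès map.*

*ii) Any two nonempty stable subsets of $S^1$ meet.*

*iii) For every graph $G_0$ as in Section 2 and every local energy, there is $\sigma>0$ such that $E_n$ converges to $\sigma\mathcal D$.*

Proof. By Lemma 4.1, i) implies ii), and ii) means that $H=S^1$. So ii) implies iii), by Lemmas 5.1 and 5.2.

Suppose now that $f$ is a Lattès map, with $\Theta$, $A$ and $\Gamma$ as in Section 2. Take a fine $\Gamma$-invariant rectilinear triangulation of $\mathbb C$ having the rotation centres among its vertices. Let $G_0$ be the image of its 1-skeleton under $\Theta$.

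Let $\|\cdot\|$ be the norm whose unit ball is a regular dodecagon. It is invariant under the linear parts of $\Gamma$, whose orders divide $12$. On a triangle of level $0$, let $e_t(u)$ be the integral of $\|\nabla u\|^2$ for the affine interpolation of $u$. Transport this definition to level $n$ by $f^n$. We get a local energy.

In the flat coordinate, $E_n(u)$ is the integral of $\|O^n\nabla u\|^2$ for the piecewise affine interpolation, where $O$ is a fixed rotation. Choose a subsequence along which $O^n$ tends to the identity. On smooth functions supported away from $P$, the Γ-limit along it is

$$\int_{\mathbb C/\Gamma}\|\nabla(u\circ\Theta)\|^2 .$$

The lower bound follows from convexity, and the upper bound from interpolation. This is not a multiple of $\mathcal D$, since the norm is not Euclidean. Thus iii) fails. ∎

## 6. Combinatorial Moduli and Random Walks

In this section $f$ is not a Lattès map.

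Let $A,B$ be disjoint closed Jordan regions. Their capacity $\operatorname{cap}(A,B)$ is the infimum of $\mathcal D(u)$ over the smooth functions equal to $0$ near $A$ and to $1$ near $B$. It is the reciprocal of the conformal modulus of the ring between them. By Carathéodory's kernel theorem, it is the limit of the capacities of Jordan regions which approximate $A,B$ from inside or from outside. Given a local energy, put

$$\operatorname{cap}_n(A,B)=\min\{E_n(u):\ u=0\text{ on }V_n\cap A,\ u=1\text{ on }V_n\cap B\}.$$

Next, let $\rho\ge0$ be a weight on the $n$-tiles. The $\rho$-length of a curve is the sum of the weights of the tiles it meets. Let $M_n(A,B)$ be the infimum of $\sum_t\rho(t)^2$ over the weights for which every curve from $A$ to $B$ has length at least $1$. Its reciprocal is Cannon's combinatorial modulus of the ring [4].

**Theorem 6.1.** *i) For every local energy, $\operatorname{cap}_n(A,B)\to\sigma\operatorname{cap}(A,B)$.*

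*ii) There is $\sigma_*>0$, depending only on $f$ and $G_0$, such that $M_n(A,B)\to\sigma_*\operatorname{cap}(A,B)$ for all $A,B$.*

Proof. i) The upper bound follows from Lemma 5.1. For the lower bound, let $u_n$ be minimizers. Their extensions are eventually $0$ on every compact subset of the interior of $A$, and $1$ on every compact subset of the interior of $B$. They are bounded in $W^{1,2}$, by Lemma 2.2 and Poincaré's inequality.

Thus every subsequence has a further subsequence converging in $L^2$, to a function $u$ equal to $0$ and $1$ on these interiors. Mollifying $u$ and approximating $A,B$ from inside gives $\mathcal D(u)\ge\operatorname{cap}(A,B)$. Now use (a).

ii) I use the medial graph of $G_0$. It has a vertex inside each edge of $G_0$, and an edge cutting off each corner of each face. Draw it close to $G_0$, so that each of its faces contains at most one point of $P$. Its preimage under $f^n$ is the medial graph of $G_n$, whose faces correspond to the faces and to the vertices of $G_n$.

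Put $e_t=(\operatorname{osc}_t)^2$ on the faces of the first kind, and $e_t=0$ on the others. Condition (E2) holds because every medial edge bounds a face of the first kind. So this is a local energy. Let $\sigma_*$ be its constant. Identifying medial vertices with edges of $G_n$, we have

$$E_n(u)=\sum_t\Big(\max_{e\subset t}u(e)-\min_{e\subset t}u(e)\Big)^2,\tag{6.1}$$

the sum being over the tiles of $G_n$.

Take Jordan regions $A^-,B^-$ in the interiors of $A,B$, and disjoint Jordan regions $A^+,B^+$ containing $A,B$ in their interiors. By i), it suffices to prove that for large $n$

$$\operatorname{cap}_n(A^-,B^-)\le M_n(A,B)\le\operatorname{cap}_n(A^+,B^+).$$

Call *chain* a sequence of tiles in which consecutive ones share an edge. The tiles met by a curve from $A$ to $B$ contain a chain of distinct tiles from $A$ to $B$. So, if $u$ is admissible for $\operatorname{cap}_n(A^+,B^+)$, the oscillations in (6.1) form an admissible weight. This proves the second inequality.

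Conversely, let $\rho$ be admissible. Put $u(e)=0$ if the medial vertex of $e$ lies in $A^-$. Otherwise, consider the chains which start at a tile containing such an edge and end at a tile containing $e$. Let $u(e)$ be the minimum of $1$ and of the weights of these chains. The oscillation of $u$ on $t$ is at most $\rho(t)$.

Every chain carries a curve, from the interior of its first tile to that of its last tile, which meets no tile outside the chain. Hence $u=1$ on $B^-$, and the first inequality follows. ∎

I now consider the energy (2.1), with its constant $\sigma$. Let $(Y^n_k)_{k\ge0}$ be the random walk on $G_n$ which leaves a vertex along an edge chosen with probability proportional to its conductance. Let $\Pi_n$ be its transition operator. Put

$$Z=2\sum_{e\subset G_0}c(e),\qquad\Delta_n=Zd^n(\Pi_n-I).$$

The stationary probability $\mu_n$ gives to a vertex the sum of the conductances at it, divided by $Zd^n$. We have $E_n(u,v)=-\int v\,\Delta_nu\,d\mu_n$.

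Since $\mu_n=d^{-n}(f^n)^*\mu_0$, Lyubich's equidistribution theorem [16] shows that $\mu_n$ converges weakly to the measure of maximal entropy $\mu$. This measure has full support and satisfies $f^*\mu=d\mu$.

Let $K>1$ be a Lipschitz constant for $f$, and put $\alpha=\log d/\log K$. Every edge of $G_n$ has diameter at least $cK^{-n}$. A disc of radius $cK^{-k}$ lies in one component of the preimage of a good disc under $f^k$. For $k\le n$, that component has $\mu_n$-measure at most $\kappa d^{-k}$. Hence

$$\mu_n(B(x,r))\le C(r^\alpha+d^{-n}),\qquad\mu(B(x,r))\le Cr^\alpha.\tag{6.2}$$

For continuous $u$ and $\psi$, I write $\Delta_\mu u=\psi$ if $\sigma\Delta u=\psi\mu$ in the sense of distributions. This is the Laplacian of the Dirichlet form $\sigma\mathcal D$ on $L^2(\mu)$.

**Lemma 6.2.** *Let $B=B(x,r)$ be a small disc, and let $\mathcal G$ be the Green function of $E_n$ with zero values outside $B$. For large $n$ and every $y\in V_n\cap B$,*

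$$\int\mathcal G(y,\cdot)\,d\mu_n\le C(r^\alpha+nd^{-n}).$$

Proof. Let $0<\ell<\mathcal G(y,y)$. By the maximum principle, $S_\ell=\{\mathcal G(y,\cdot)>\ell\}$ is a connected set of vertices containing $y$. Let $S_\ell'$ be the continuum obtained by adding the edges between its points.

The function $v=\min(\mathcal G(y,\cdot),\ell)$ satisfies

$$E_n(v)\le E_n\big(\mathcal G(y,\cdot),v\big)=\ell.$$

Its extension equals $\ell$ on $S_\ell'$ and vanishes outside $2B$. A continuum of diameter $\varrho$ in $2B$ has capacity at least $c/\log(Cr/\varrho)$ relative to $2B$. Therefore Lemma 2.2 gives

$$\operatorname{diam}S_\ell'\le Cre^{-c\ell}.$$

The current leaving $y$ is $1$. So $\mathcal G(y,y)-\mathcal G(y,z)\le C$ for the neighbours $z$ of $y$, and $S_\ell'$ contains an edge when $\ell<\mathcal G(y,y)-C$. The lower bound on the diameters of edges now gives $\mathcal G(y,y)\le Cn$.

To conclude, integrate $\mu_n(S_\ell)$ over $0<\ell<\mathcal G(y,y)$ and use (6.2). ∎

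**Lemma 6.3.** *Let $\varphi$ be continuous, and let $u_n$ solve $u_n-\Delta_nu_n=\varphi$ on $V_n$. Then $\tilde u_n$ converges uniformly to a function $u$ such that $u-\Delta_\mu u=\varphi$.*

Proof. The quantities $\|u_n\|_\infty$, $\|\Delta_nu_n\|_\infty$ and $E_n(u_n)$ are bounded. Fix a point $x$ and a small $\delta>0$. Let $o_n(r)$ be the sum of $\operatorname{osc}_tu_n$ over the tiles meeting $\partial B(x,r)$. For large $n$, the Cauchy–Schwarz inequality, (E2) and Lemma 2.1 i) give

$$\int_\delta^{\sqrt\delta}o_n(r)\frac{dr}r\le C\sum_t\operatorname{osc}_tu_n\,\frac{\operatorname{diam}t}{\operatorname{dist}(x,t)}\le C\Big(\log\frac1\delta\Big)^{1/2}.$$

Here the sum is over the tiles meeting the annulus. So $o_n(r)\le C(\log\frac1\delta)^{-1/2}$ for some $r\in(\delta,\sqrt\delta)$.

The walk leaves $B(x,r)$ at a vertex of a tile meeting the circle, and $u_n$ oscillates by at most $o_n(r)$ on these vertices. By Green's formula and Lemma 6.2, the oscillation of $u_n$ on $V_n\cap B(x,\delta)$ is at most

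$$C\Big(\log\frac1\delta\Big)^{-1/2}+C\big(\delta^{\alpha/2}+nd^{-n}\big).$$

Thus the functions $\tilde u_n$ are equicontinuous.

Let $u$ be the uniform limit of a subsequence. The function $u_n$ minimizes $E_n(v)+\int(v-\varphi)^2d\mu_n$. Put

$$J(v)=\sigma\mathcal D(v)+\int(v-\varphi)^2d\mu.$$

By (a) and Lemma 5.1, $J(u)\le J(v)$ for every smooth $v$. By mollification, the same holds for every continuous $v\in W^{1,2}$. The minimizer is unique by strict convexity, so the whole sequence converges. Its Euler equation is $u-\Delta_\mu u=\varphi$. ∎

**Lemma 6.4.** *The operator $\Delta_\mu$ generates a conservative Feller semigroup.*

Proof. We have $\Delta_\mu1=0$, and $I-\Delta_\mu$ is onto by Lemma 6.3. Suppose $u$ has a maximum at $x$ and $\Delta_\mu u(x)>0$. Then $u$ is subharmonic, hence constant, near $x$. This is impossible, as $\mu$ has full support. So the positive maximum principle holds. By the Hille–Yosida theorem [11, Theorem 4.2.2], it remains to show that the domain is dense.

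Let $\varphi$ be smooth, and let $(\chi_v)$ be the partition of unity of level $k$ from Lemma 2.2. Its supports have diameters at most $\delta_k=C\vartheta^k$, and $\int\chi_vd\mu\ge cd^{-k}$. Put

$$\beta_k=\sum_v\Big(\int\chi_v\,\Delta\varphi\,dA\Big)\pi_v,\qquad\pi_v=\frac{\chi_v\,\mu}{\int\chi_v\,d\mu}.$$

This measure has total mass zero and a continuous density with respect to $\mu$. Consider its potential

$$u_k(x)=\frac1{2\pi}\int\log|x-y|\,d\beta_k(y),$$

where $|x-y|$ is the chordal distance. By (6.2), $u_k$ is continuous, and $\Delta u_k=\beta_k$. So $u_k$ lies in the domain of $\Delta_\mu$.

Compare $u_k(x)$ with the potential of $\Delta\varphi\,dA$, which is $\varphi(x)$ up to a constant. The terms whose supports are at distance at least $\sqrt{\delta_k}$ from $x$ contribute $O(\sqrt{\delta_k})$ to the difference. The remaining terms have total mass $O(\delta_k)$. Since $\pi_v\le Cd^k\mu$, (6.2) gives

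$$\int\big|\log|x-y|\big|\,d\pi_v(y)\le Ck.$$

So they contribute $O(k\delta_k)$. Hence $u_k$ converges uniformly to $\varphi$, up to a constant. ∎

The process generated by $\Delta_\mu$ is Brownian motion on the sphere, run with speed measure $\mu$.

**Theorem 6.5.** *Let $f$ be a postcritically finite rational map of degree $d$, without periodic critical points, which is not a Lattès map. Let $G_0$ be as in Section 2, with arbitrary positive conductances. If the walks start at points $x_n\in V_n$ and $x_n\to x$, then*

$$\big(Y^n_{\lfloor Zd^nt\rfloor}\big)_{t\ge0}$$

*converges in law, in the Skorokhod space, to the diffusion generated by $\Delta_\mu$ and started at $x$.*

Proof. Let $u$ be in the domain of $\Delta_\mu$, and apply Lemma 6.3 to $\varphi=u-\Delta_\mu u$. By the maximum principle, the limit in that lemma is $u$. So we get functions $u_n$ with

$$\sup_{V_n}|u_n-u|\to0,\qquad\sup_{V_n}|\Delta_nu_n-\Delta_\mu u|\to0.$$

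When the limit operator generates a Feller semigroup, such an approximation on its domain implies the convergence of the Markov chains [11, Theorems 1.6.5 and 4.2.12]. Lemma 6.4 supplies this hypothesis. The limit has continuous paths, since the steps have length at most $C\vartheta^n$. ∎

**Remark 6.6.** Let $\pi$ be a nonconstant holomorphic map from a compact Riemann surface to the sphere, branched only over $P$. The convergence results hold for the graphs $\pi^{-1}(G_n)$ as well, with the same $\sigma$. Indeed, Lemma 2.1 i) and Lemma 2.2 have the same proofs with $f^n\circ\pi$ in place of $f^n$. Lemma 3.1 and Corollary 4.4 are transported by the local inverses of $\pi$. The remaining arguments are local, apart from Lemma 6.4, where one uses the Green function of the surface. This covers the closed pentagonal surfaces and the snowsphere of the Introduction.

**Remark 6.7.** The proof gives neither the value of $\sigma$ nor a rate of convergence. It does not apply when $f$ has periodic critical points, since then the valences can be unbounded and (F2) fails.
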